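\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Zbar}{\overline{Z}}

\begin{document}

\title{Irreducibility of Newton and Ekedahl--Oort strata of curves of large genus}
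\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM_g$ be the moduli space of curves of genus $g$ in odd characteristic. We prove that every Newton stratum, every Ekedahl--Oort stratum and every central leaf of bounded codimension cuts out an irreducible subvariety of $\cM_g$ once $g$ is large. The bound on $g$ does not depend on the characteristic. This answers, in that range, Pries's question on the number of components of these strata. The main tool is a Hermitian matrix over a truncated Cartier ring, which records how the $p$-divisible group changes when annuli are sewn into a curve. We use it first to pinch handles without leaving a leaf, and then to connect the resulting nodal curves to each other.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic $p\ge3$. Irreducible spaces are nonempty by convention, and all loci carry their reduced structure. The moduli space $\cA_g$ of principally polarized abelian varieties $A$ is partitioned into \emph{Newton strata} by the isogeny class of $A[p^\infty]$, into \emph{Ekedahl--Oort strata} by the isomorphism class of $A[p]$, and into \emph{central leaves} by the isomorphism class of $A[p^\infty]$ with its polarization. The last partition refines the other two. The following is due to Chai--Oort and Ekedahl--van der Geer.

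\begin{theorem}[\cite{CO}, {\cite[Theorem 11.5]{EG}}]\label{thmknown}
A Newton stratum, Ekedahl--Oort stratum or central leaf of $\cA_g$ is irreducible if it is not contained in the supersingular locus.
\end{theorem}

Much less is known about the preimages of these loci under the Torelli map $\tau\colon\cM_g\to\cA_g$. Faber and van der Geer \cite{FG} found the dimensions of the $p$-rank strata, and Achter and Pries \cite{AP} computed the monodromy of their components. Pries showed that the curves of $a$-number at least two have codimension three \cite{P09}, and gave an inductive method that increases the genus and the $p$-rank together \cite{P18}. Pries and Ulmer \cite{PU} showed that every $p$-torsion type occurs as a direct factor for some Jacobian. These results do not count components. Pries asks for the number of irreducible components of the strata of $\cM_g$ in \cite[\S 6.5.2]{P25}, and notes that it is unknown in almost all cases.

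We answer this question when the genus is large compared with the codimension. Our main result treats the finest of the three partitions.

\begin{theorem}\label{thmleaf}
For every $h\ge0$ there is an integer $g_0(h)$, independent of $p$, with the following property. If $g\ge g_0(h)$ and $\mathcal L\subset\cA_g$ is a central leaf of $p$-rank $g-h$, then $\tau^{-1}(\mathcal L)$ is irreducible.
\end{theorem}

From it we deduce an analog of Theorem \ref{thmknown} for curves.

\begin{theorem}\label{thmstrata}
Let $\Sigma\subset\cA_g$ be an irreducible, locally closed union of central leaves, of codimension $c$. If $g>c$ and $g\ge\max_{h\le c}g_0(h)$, then $\tau^{-1}(\Sigma)$ is irreducible of codimension $c$. In particular, for such $g$, this holds when $\Sigma$ is
\begin{itemize}
\item any Newton stratum of codimension $c$;
\item any Ekedahl--Oort stratum of codimension $c$;
\item the locus of $a$-number at least $a$, where $c=a(a+1)/2$.
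\end{itemize}
\end{theorem}

\begin{remark}
Some lower bound on $g$ is necessary, since the supersingular locus of $\cM_2$ is reducible for large $p$ (see \cite{LO}). We do not try to optimize $g_0(h)$, and we prove nothing for $p=2$.
\end{remark}

The plan of the proof is borrowed from the stable classification of covers of surfaces by Livingston \cite{Li} and Dunfield--Thurston \cite{DT}: first split off trivial handles, then use them as room to move. Induction through the boundary of $\cM_g$ is also the method of \cite{FG,AP,P09}. The difficulty here is that a degeneration may leave the leaf, or may break the $p$-divisible group over several components of the curve. At such points the strata behave badly. For instance, the locus of $a$-number at least two in $\Mbar_g$ has components inside the boundary \cite{P09}. We get past these points with an exact sewing formula. It has the same shape as Yamada's formula for complex period matrices \cite{Y}.

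\subsection{Structure}
Section \ref{secstrata} collects facts on leaves and on degenerations of curves. In Section \ref{secsewing} we attach a Hermitian matrix to a curve and prove the sewing formula. Section \ref{secpinch} shows that each component of a leaf degenerates, within the leaf, to a nodal curve of bounded geometric genus. Section \ref{secexchange} proves the local statement that compares two such curves. Theorems \ref{thmleaf} and \ref{thmstrata} are proved in Section \ref{secproofs}.

\section{Leaves and stable curves}\label{secstrata}

\subsection{Central leaves}
A \emph{polarized group} $\bX=(X,\lambda)$ is a local-local $p$-divisible group with a principal quasi-polarization. If $X$ has dimension $h$, then its universal deformation space $\Def(\bX)$ over $k$ is the spectrum of a power series ring in $h(h+1)/2$ variables. The generic fiber of the universal deformation is ordinary.

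For a family of principally quasi-polarized $p$-divisible groups over $S$, let $S(\bX)\subset S(X)$ be the sets of points where the local-local part is geometrically isomorphic to $\bX$, respectively to $X$. We use the following facts.
\begin{itemize}
\item[(L1)] If $S$ is excellent, then $S(X)$ is locally closed and $S(\bX)$ is a union of connected components of $S(X)$. The leaves $\cA_g(\bX)$ are smooth \cite[Theorems 2.2, 3.3, 3.13]{O}.
\item[(L2)] A $p$-divisible group of dimension $h$ and height $2h$ over an algebraically closed field is determined by its $p^h$-torsion \cite{LNV}. Polarized groups of dimension $h$ are also determined by a truncation of bounded level \cite{O,V}.
\end{itemize}

We call a map of spectra of power series rings over $k$ a \emph{submersion} if it is surjective on tangent spaces at the closed points. It then has the form $\Spec R[[z_1,\dots,z_e]]\to\Spec R$. Hence the preimage of an irreducible closed set is irreducible, dominates that set, and has the same codimension.

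If $A\in\cA_g(k)$ has local-local part $\bY$, then $\Def(A)\to\Def(\bY)$ is a submersion, by the Serre--Tate theorem. It follows that $\Def(\bY)(X)$ is regular. It also follows that the codimension $c(\bX)$ of $\cA_g(\bX)$ is independent of $g$, and that $c(\bX)\le h(h+1)/2$.

Let $C$ be a nodal curve with normalization $\widetilde C$. We write $\bX(C)$ for the local-local part of $\operatorname{Jac}(\widetilde C)[p^\infty]$, $h(C)$ for its dimension, and $M(C)$ for its contravariant Dieudonn\'e module. The cotangent space of $X(C)$ is the subspace $N(C)\subset H^0(\widetilde C,\Omega^1)$ on which the Cartier operator is nilpotent.

Suppose $C$ is stable. Over $\Def(C)$, the formal completion of the Jacobian is an extension of a principally polarized abelian scheme by a torus \cite[Chapters II, III]{FC}. The abelian part gives a map
\[\psi_C\colon\Def(C)\longrightarrow\Def(\bX(C)).\]
For every $s\in\Def(C)$, the group $\bX(C_s)$ is the local-local part of the fiber at $\psi_C(s)$. The sets $\Mbar_g(\bX)\subset\Mbar_g(X)$ are constructible, as one sees on each boundary stratum. By (L1) they are locally closed, and the first is open and closed in the second.

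\subsection{Spanning nodes}
Let $\cC'$ be a projective nodal curve over a Noetherian ring $B$, possibly disconnected. Choose disjoint smooth sections $P_i,P_i'$ with formal coordinates $x_i,y_i$, for $1\le i\le m$. \emph{Sewing} replaces the formal discs at $P_i$ and $P'_i$ by the formal annulus $x_iy_i=t_i$. It produces a nodal curve over $B[[t_1,\dots,t_m]]$. If $B$ is the universal deformation ring of a stable pointed curve, the result is the universal deformation of the curve obtained by gluing each $P_i$ to $P_i'$.

\begin{definition}
Let $N$ be a finite-dimensional space of $1$-forms that are regular at all $P_i,P_i'$. The pairs $(P_i,P_i')$ \emph{span} $N$ if the functionals
\begin{equation}\label{eqnspan}
\omega\omega'\longmapsto\omega(P_i)\omega'(P_i')+\omega(P_i')\omega'(P_i)
\end{equation}
span the dual of $\Sym^2N$. A stable curve $C$ is \emph{spanning} if the pairs above its nodes span $N(C)$.
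\end{definition}

Since $p\ne2$, no nonzero element of $\Sym^2N$ is killed by all pairs of points. So if $\dim\Sym^2N\le e$, then $N$ is spanned by any collection that contains $e$ general pairs for each pair of components, equal or not.

\begin{lemma}\label{lemspan}
Let $C$ be a spanning curve of genus $g$, and put $\bX=\bX(C)$.
\begin{enumerate}
\item The map $\psi_C$ is a submersion, and so is its restriction to the sewing directions $\Spec k[[t]]$.
\item The locus $\Mbar_g(\bX)$ is smooth of codimension $c(\bX)$ at $C$.
\item If the nodes still span after any one of them is omitted, then every point of $\Def(\bX)$ is the image of a point $s$ with $C_s$ smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
We recall the first-order variational formula of Fay and Yamada \cite{F,Y}. The invariant forms on the abelian part are the sections of the dualizing sheaf with no constant term on any annulus. On these, the Kodaira--Spencer map of the abelian part is the restriction of the logarithmic Kodaira--Spencer map of the Jacobian \cite[III.9]{FC}, which is multiplication of forms. Write two such forms on the $i$-th annulus as $(ax+by+\cdots)dx/x$ and $(a'x+b'y+\cdots)dx/x$. Up to sign, $t_i\partial/\partial t_i$ pairs with their product to give its constant term, which is $t_i(ab'+a'b)+O(t_i^2)$.

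Thus $d\psi_C(\partial/\partial t_i)$ is the functional \eqref{eqnspan}, up to sign. This proves (1), and (2) follows. In (3), each $(\psi_C,t_i)$ is a submersion. So no $t_i$ vanishes identically on the preimage of an irreducible closed set.
\end{proof}

\subsection{Degenerations with many loops}
A \emph{loop} on a component $R$ of a nodal curve is a node with both branches on $R$. We will often use that codimension does not increase under pullback along a morphism of smooth stacks.

\begin{lemma}\label{lemloops}
Fix $c$ and $m$, and let $g$ be large in terms of $c$ and $m$. Then every irreducible closed $Z\subset\Mbar_g$ of codimension at most $c$ contains a curve $C$ with $h(C)\le c$ that has $m$ loops on one component.
\end{lemma}

\begin{proof}
Complete subvarieties of $\cM_\gamma$ have dimension at most $\gamma-2$ for $\gamma\ge2$, in any characteristic \cite{Lo}. A complete family of configurations of distinct points on a fixed curve has dimension at most one. Hence complete subvarieties of $\cM_{\gamma,\nu}$ have dimension at most $\max(\gamma-1,0)$; the cases $\gamma\le1$ are clear.

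Choose a curve in $Z$ with as many nodes as possible, and let $\Gamma$ be its dual graph. The preimage of $Z$ in $\prod_v\Mbar_{g_v,n_v}$ misses the boundary and has codimension at most $c$. Therefore
\[\sum_v\bigl(3g_v-3+n_v-\max(g_v-1,0)\bigr)\le c.\]
Each summand is at least $\max(g_v,n_v-3)$. So $\Gamma$ has valences at most $c+3$ and first Betti number at least $g-c$. It has at most $2g$ vertices.

Cut a spanning tree of $\Gamma$ into $O(g^{1/3})$ subtrees with $O(g^{2/3})$ vertices each, where the constants depend only on $c$. This can be done by repeatedly removing a minimal branch with at least $g^{2/3}$ vertices. Each subtree meets $O(g^{2/3})$ edges of $\Gamma$. For large $g$, among any $g/2$ edges outside the spanning tree, more than $m$ join the same two subtrees, which may coincide. These subtrees induce a connected subgraph of Betti number at least $m$. Discard it, together with the edges that meet it, and repeat. We obtain $c+1$ disjoint subgraphs of this kind.

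Contract each of them to a vertex. The preimage of $Z$ in the new product of moduli spaces is nonempty and has codimension at most $c$. It therefore surjects onto one of the $c+1$ new factors. That factor has genus at least $m$, so $Z$ contains a curve with $m$ loops on one component.

Finally, these loops determine a component of the preimage of $Z$ in $\Mbar_{g-m,2m}$. At its general point they are still loops on one component. Smooth curves with $h\ge j$ have codimension $j$ \cite[Theorem 2.3]{FG}, so this general point has $h\le c$.
\end{proof}

\section{The sewing formula}\label{secsewing}

\subsection{Hermitian matrices}
Fix $n\ge1$. For a $k$-algebra $\Lambda$, let $E(\Lambda)$ be the Cartier ring of $\Lambda$ modulo $F^n$ and $V^n$. Its elements are uniquely of the form $\sum_{0\le v,l<n}V^v[a_{vl}]F^l$, with $a_{vl}\in\Lambda$. Addition is given by the Witt polynomials, and
\begin{equation}\label{eqnmult}
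V^v[a]F^l\cdot V^{v'}[b]F^{l'}=V^{v+v'}[a^{p^{v'}}b^{p^l}]F^{l+l'}.
\end{equation}
The rule $(V^v[a]F^l)^*=V^l[a]F^v$ defines an anti-involution, which we extend to matrices by transposition.

A matrix is \emph{Hermitian} if $A^*=A$. Writing $A_{\alpha\alpha'}=\sum V^v[\theta_{\alpha v,\alpha' l}]F^l$, we identify Hermitian $r\times r$ matrices with symmetric $rn\times rn$ matrices $\theta$. Over a perfect field $K$ we put
\[\ker A=\{\xi\in E(K)^r:\xi A=0\}.\]
For a Dieudonn\'e module $M$, free over $W(K)$, we put
\[M\{n\}=\{x\in M[1/p]/M: F^nx=V^nx=0\}.\]
Both are left $E(K)$-modules.

\begin{lemma}\label{lemdetermine}
Let $M,M'$ be the Dieudonn\'e modules of polarized groups over an algebraically closed field. Suppose $M$ has rank $2h>0$ and $n>2h^2$. If $M\{n\}\cong M'\{n\}$, then $M\cong M'$.
\end{lemma}

\begin{proof}
The operators $F^{2h}$ and $V^{2h}$ kill $p^{-1}M/M$. The hypothesis then shows that, in $p^{-1}M'/M'$, the submodules killed by $(F,V)^{2h}$ and by $(F,V)^n$ agree and have dimension $2h$. The socle filtration has therefore stopped, and $M'$ has rank $2h$. Now $F^n$ and $V^n$ kill both $p^{-h}M/M$ and $p^{-h}M'/M'$. Taking $p^h$-torsion gives $M/p^h\cong M'/p^h$, and (L2) applies.
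\end{proof}

The next presentation is a form of Norman's displays \cite{N}.

\begin{lemma}\label{lempresent}
If $M$ is the Dieudonn\'e module of a polarized group of dimension $h$ over $k$, then $M\{n\}\cong\ker A$ for some Hermitian $h\times h$ matrix $A$.
\end{lemma}

\begin{proof}
Choose a Lagrangian summand $L\subset M$ whose reduction is transverse to $FM/pM$ and to $VM/pM$. Then $M=L\oplus FL=L\oplus VL$, and $FL$, $VL$ are Lagrangian. Let $e$ be a basis of $L$, written as a column. The dual basis of $FL$ is $BFe$ for some $B\in\operatorname{GL}_h(W(k))$. Since $\langle Fx,y\rangle=\langle x,Vy\rangle^\sigma$, the dual basis of $VL$ is $-VB^{\top}e$. The difference of these bases is $Se$ with $S$ symmetric. Thus the Hermitian matrix $A=BF+VB^\top-S$ kills $e$.

Let $\mathbb E=W(k)[F,V]$. Right multiplication by $A$ on $\mathbb E^h$ is injective, as $B$ is invertible. Its cokernel is spanned over $W(k)$ by $e$ and $Fe$, so it is $M$. Hence $\ker A=\operatorname{Tor}_1^{\mathbb E}(E(k),M)$. The resolution $0\to p^n\mathbb E\to F^n\mathbb E\oplus V^n\mathbb E\to\mathbb E$ of $E(k)$ identifies this module with $(F^nM\cap V^nM)/p^nM\cong M\{n\}$.
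\end{proof}

\subsection{Witt vectors on the boundary of a disc}
Let $K\supset k$ be algebraically closed and complete for a valuation of rank at most one that is trivial on $k$. Let $O$ be its valuation ring and $\mathfrak m$ the maximal ideal. For a reduced $O$-algebra $R$, put
\[\cB(R)=W_n(R)/F^nW_n(R).\]
This is a left $E(O)$-module. It has a filtration with $n^2$ graded pieces $V^vF^l(R/R^p)$, ordered first by $v$ and then by $l$.

For a smooth projective curve $C/K$ we have $H^1(C,W_n\cO)=H^1(C,W\cO)/V^n$, and $H^1(C,W\cO)$ is the sum of $M(C)$ and a part on which $F$ is bijective \cite{Se,Od}. Therefore
\begin{equation}\label{eqnH0}
H^0(C,\cB)\cong M(C)\{n\}.
\end{equation}
The isomorphism is the connecting map followed by $V^{-n}$, so it is linear. It also holds for nodal curves, because normalization does not change $\cB$.

The filtration shows that every element of $\cB(O((x)))$ has a unique expansion $\sum_{p\nmid j}a_j[x^j]$ with $a_j\in E(O)$. Define
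\[\Bigl\langle\sum a_j[x^j],\sum b_j[x^j]\Bigr\rangle=\sum_j j\,a_{-j}b_j^*\in E(O).\]

\begin{lemma}\label{lemresidue}
Let $C/K$ be a projective nodal curve, and let $\Pi$ be a finite set of smooth points, with formal coordinates, whose complement $U$ is affine. Then $\sum_{P\in\Pi}\langle\phi,\phi'\rangle_P=0$ for all $\phi,\phi'\in\cB(U)$.
\end{lemma}

\begin{proof}
We may assume $C$ is smooth. Grade $E(K)$ by $l-v$, so that the part of degree zero is $W_n(K)$. Every nonzero element has a left multiple with nonzero part of degree zero. As the pairing is linear in $\phi$, it suffices to treat its degree zero part $\langle\,,\rangle^0$.

Lift $C$, $\Pi$ and the coordinates to $W(K)$. Represent $\phi$ by a Witt vector $(f_0,\dots,f_n)$, choose lifts $\tilde f_v$, and put $w(\phi)=\sum p^v\tilde f_v^{\,p^{n-v}}$. Modulo $p^{n+1}$ this is additive in the Witt vector, and $dw(\phi)\equiv0\pmod{p^n}$. So $\res_P w(\phi)\,dw(\phi')$ can be computed modulo $p^{2n}$ one term at a time.

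Take the terms $V^v[a]F^l[x^{-j}]$ and $V^{v'}[b]F^{l'}[x^{j'}]$. Their residue vanishes unless $j=j'$ and $v+l'=v'+l$. In that case it is
\[p^n\cdot j\,p^{v+l'}[a^{p^{n-v}}b^{p^{n-v'}}].\]
Comparing with \eqref{eqnmult}, we get $\res_Pw(\phi)\,dw(\phi')\equiv p^n\sigma^n\langle\phi,\phi'\rangle^0_P\pmod{p^{2n}}$. The residue theorem on the lifted curve finishes the proof.
\end{proof}

\subsection{The Hermitian matrix of a curve}\label{secgreen}
Let $\cC'$ be a projective nodal curve over $O$, possibly disconnected. Let $r$ be the $a$-number of its special fiber, that is, the dimension of the space of exact regular forms on the normalization. Choose disjoint smooth sections $Q_1,\dots,Q_r$ such that no nonzero form in this space vanishes at all of their reductions. Enlarge them to a finite set $\Pi$ of disjoint smooth sections, with formal coordinates, whose complement $U$ is affine.

For each index $\nu=(P,j)$ with $P\in\Pi$, $j>0$ and $p\nmid j$, define two elements at $P$ by
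\[(e^\nu,e_\nu)=\begin{cases}([x],\,-[x^{-1}])&\text{if }\nu=(Q_\alpha,1),\\ (j^{-1}[x^{-j}],\,[x^j])&\text{otherwise.}\end{cases}\]
Then $\langle e^\nu,e_\nu\rangle=1=-\langle e_\nu,e^\nu\rangle$, and all other pairings among these elements vanish. We write the expansions of $\phi\in\cB(U)$ along $\Pi$ as $\sum\xi_\nu e^\nu+\sum\eta_\nu e_\nu$.

\begin{lemma}\label{lemgreen}
The map $\phi\mapsto\xi$ is an isomorphism $\cB(U)\to\bigoplus_\nu E(O)$. Moreover, $\eta=\xi G$ for a Hermitian matrix $G$ with entries in $E(O)$.
\end{lemma}

\begin{proof}
By the filtration, it suffices to prove the first claim for $n=1$. Consider the two-term complex given by $\phi\mapsto\xi$. It is obtained from the cone of the relative Frobenius on $R\Gamma(\cC',\cO)$ by allowing $r$ simple poles and imposing $r$ linear conditions. So it is perfect, has Euler characteristic zero, and commutes with reduction. By Nakayama's lemma, we need only prove injectivity on the special fiber.

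Suppose $\xi=0$ there. Then $\phi$ has at most simple poles at the $Q_\alpha$ and no other poles. Pair $\phi$ with the global sections of $\cB$. By Lemma \ref{lemresidue} and the choice of the $Q_\alpha$, it has no poles at all. Thus $d\phi$ is an exact regular form vanishing at every $Q_\alpha$, and $\phi=0$.

Let $\gamma^\nu=e^\nu+\sum_\mu G_{\nu\mu}e_\mu$ be the resulting basis of $\cB(U)$. Lemma \ref{lemresidue} gives $0=\langle\gamma^\nu,\gamma^\mu\rangle=G_{\mu\nu}^*-G_{\nu\mu}$.
\end{proof}

Put $\gamma_\alpha=\gamma^{(Q_\alpha,1)}$. These sections are regular away from $Q_1,\dots,Q_r$. By uniqueness they do not depend on the rest of $\Pi$, and they commute with extension of $O$.

Now suppose that $\Pi\setminus\{Q_1,\dots,Q_r\}$ contains sewing pairs $(P_i,P_i')$. Call $(P_i,j)$ and $(P_i',j)$ the \emph{sewing indices}. Write the part of $G$ indexed by the $(Q_\alpha,1)$ and the sewing indices as
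\[\begin{pmatrix}A&b\\ b^*&q\end{pmatrix}.\]
The rows of $b$ are the expansions of the $\gamma_\alpha$ at the sewing points. Let $T$ be the Hermitian matrix with entries $j[t_i^j]$ in the two positions that link $(P_i,j)$ with $(P_i',j)$, and zeros elsewhere. For a column $\beta$ of sections of $\cB$ that are regular at the sewing points, with matrix of expansions $b_\beta$, put
\[\Theta_\beta(t)=b_\beta\,T(1-qT)^{-1}b_\beta^*=\sum_{s\ge0}b_\beta\,T(qT)^sb_\beta^*.\]
By \eqref{eqnmult}, this converges to a Hermitian matrix over $E(O[[t]])$.

\begin{proposition}\label{propsewing}
Let $t_1,\dots,t_m\in\mathfrak m$, and let $C_t$ be the generic fiber of the sewn curve. Then
\[M(C_t)\{n\}\cong\ker\bigl(A+\Theta_\gamma(t)\bigr).\]
\end{proposition}

\begin{proof}
Hats denote completion for the valuation. The completion of the sewn curve is patched from $\widehat U$, the annuli $O[[x_i,y_i]]/(x_iy_i-t_i)$, and the discs $O[[x]]$ at the other points of $\Pi$. The overlaps are the rings $O((x))^\wedge$. The corresponding two-term complex computes the cohomology of $\cO$. By the filtration, it also computes that of $W_n\cO$ and of $\cB$. The same holds after tensoring all the rings with $K$.

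Lemma \ref{lemgreen} extends to $\widehat U$ by continuity, with $\xi_\nu\to0$. A section on the $i$-th annulus has the form $\sum_{j>0}(a_j[x_i^j]+a_j'[y_i^j])$, and $[y_i^j]=[t_i^j][x_i^{-j}]$. Write $\xi_Q,\eta_Q$ for the entries at the $(Q_\alpha,1)$, and $\xi_P,\eta_P$ for those at the sewing indices. A section on $\widehat U$ extends over the discs and annuli exactly when all other $\xi_\nu$ vanish and
\[\eta_Q=0,\qquad\xi_P=\eta_PT.\]
Since $\eta_P=\xi_Qb+\xi_Pq$, the second equation has the unique solution $\xi_P=\xi_QbT(1-qT)^{-1}$. Then $\eta_Q=\xi_QA+\xi_Pb^*=\xi_Q(A+\Theta_\gamma(t))$. Every section over $K$ becomes integral after multiplication by a small Teichm\"uller scalar. The result now follows from \eqref{eqnH0}.
\end{proof}

\begin{example}
For $n=1$ we have $E(K)=K$. The proposition then expresses the $a$-number of $C_t$ as the corank of a symmetric matrix.
\end{example}

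\subsection{The linear term}
Let $\beta_1,\dots,\beta_\rho$ be sections of $\cB$ on a smooth affine formal open subset that contains the sewing points. Represent $\beta_\alpha$ by a Witt vector $(f_{\alpha0},\dots,f_{\alpha,n-1})$, and put
\[\omega_{\alpha v}=\sum_{w\le v}f_{\alpha w}^{\,p^{v-w}-1}df_{\alpha w},\qquad0\le v<n.\]
Let $N_\beta$ be the span of the reductions of these forms. The Cartier operator sends $\bar\omega_{\alpha v}$ to $\bar\omega_{\alpha,v-1}$ and kills $\bar\omega_{\alpha0}$. So $\dim N_\beta=\rho n$ if the forms $d\bar f_{\alpha0}$ are linearly independent. In that case we call $\beta$ \emph{nondegenerate}.

\begin{lemma}\label{lemlinear}
Suppose $\beta$ is nondegenerate and the reductions of the sewing pairs span $N_\beta$. Then the $\rho n(\rho n+1)/2$ coordinates of $\Theta_\beta(t)$ have linear terms that are linearly independent modulo $\mathfrak m$.
\end{lemma}

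\begin{proof}
Let $c_{\alpha v}(P)$ be the $V^vF^0$-coordinate of the coefficient of $[x]$ in $\beta_\alpha$ at $P$. Modulo $(t)^2$, only $s=0$ and $j=1$ contribute to $\Theta_\beta$, and the Witt carries vanish. By \eqref{eqnmult}, so do the terms with an $F$ to the left of $[t_i]$ or a $V$ to its right. Hence
\[\theta_{\alpha v,\alpha'l}\equiv\sum_it_i\bigl(c_{\alpha v}(P_i)c_{\alpha'l}(P_i')+c_{\alpha v}(P_i')c_{\alpha'l}(P_i)\bigr)\pmod{(t)^2}.\]
Serre's map $\partial(f_0,\dots,f_{n-1})=\sum f_w^{p^{n-1-w}-1}df_w$ is additive and kills the image of $F$ \cite[\S 7]{Se}. The form $\partial V^w[ax^j]$ vanishes at $x=0$ unless $w=n-1$ and $j=1$. Since $\omega_{\alpha v}=\partial V^{n-1-v}\beta_\alpha$, its value at $P$ is $c_{\alpha v}(P)\,dx$. The coefficient of $t_i$ therefore reduces to the functional \eqref{eqnspan}.
\end{proof}

\section{Pinching handles inside a leaf}\label{secpinch}

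From now on $\bX$ is a polarized group over $k$ of dimension $h\ge1$, with Dieudonn\'e module $M$, and $n=2h^2+1$. A quantity is \emph{bounded} if it is bounded in terms of $h$ alone. Bars denote closures in $\Mbar_g$.

\begin{proposition}\label{proppinch}
There is a bounded $g_1$ such that, for $g\ge g_1$ and every irreducible component $Z$ of $\cM_g(\bX)$, the set $\Zbar\cap\Mbar_g(\bX)$ contains an irreducible spanning curve. Its geometric genus is at least two and less than $g$.
\end{proposition}

The sections $\gamma_\alpha$ may reduce to zero on the component that carries the handles, so Lemma \ref{lemlinear} need not apply to them. We will express them through a bounded number of nondegenerate sections $\beta$, and then keep the larger matrix $\Theta_\beta$ constant.

\begin{proof}
Put $c=h(h+1)/2$, $e_0=cn^3(cn^3+1)/2$ and $m=e_0+2c$. The codimension of $Z$ is at most $c$. By Lemma \ref{lemloops}, for large $g$ there is a curve $C_0\in\Zbar$ with $h(C_0)\le c$ and with $m+2$ loops on a component $R$. Normalizing $m$ of them gives a connected stable curve $C_0'$. Write
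\[\Def(C_0)=\Spec k[[s,u,t]],\]
where $s$ deforms $C_0'$, the $2m$ variables $u$ move the sewing points, and $t_1,\dots,t_m$ are the sewing parameters. Let $Z^\circ\subset Z$ be the complement of the other components of $\cM_g(\bX)$. It is open and dense in $\Zbar$.

\emph{Step 1: fixing the curve.} Choose an arc $\Spec k[[\pi]]\to\Def(C_0)$ through the closed point whose generic point lies in $Z^\circ$. Its coordinates $s(\pi)$ define a deformation $\cC'$ of $C_0'$ with smooth generic fiber. Let $O$ be the valuation ring of the completed algebraic closure of $k((\pi))$; its residue field is $k$. Apply \S\ref{secgreen} to $\cC'_O$, choosing the $Q_\alpha$ away from the sewing points. We get $A$ and $\gamma_1,\dots,\gamma_r$, with $r\le c$.

Choose a smooth affine open subset of $C_0'$, lying on $R$, that contains the sewing points and no $Q_\alpha$. Let $\mathcal R$ be the corresponding formal coordinate ring over $O$. We claim that
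\begin{equation}\label{eqnfactor}
\gamma|_{\mathcal R}=\epsilon\beta,\qquad\beta=([f_1],\dots,[f_\rho])^\top,
\end{equation}
for a matrix $\epsilon$ over $E(O)$ and a nondegenerate $\beta$ with $\rho\le rn^2$.

Indeed, $\mathcal R/\mathcal R^p$ comes by base change from a complete flat $k[[\pi]]$-module. So it is a completed direct sum of copies of $O$. By Gaussian elimination, a finite system with independent reductions can be enlarged by at most one element, keeping that property, so that its $O$-span contains a given vector. Go through the $n^2$ graded pieces of $\cB(\mathcal R)$ in order. At each piece, enlarge the system $(f_\alpha)$ to span the leading terms of the $r$ current remainders, and subtract the corresponding combinations of the $V^vF^l[f_\alpha]$. This proves \eqref{eqnfactor}.

The space $N_\beta$ is defined over $k$, and $e:=\dim\Sym^2N_\beta\le e_0$.

\emph{Step 2: moving the sewing points.} Pull $\Zbar$ back to $\Spec k[[\pi,u,t]]$ along $s=s(\pi)$. Let $Y$ be a component that contains the arc. Then $\dim Y\ge3m+1-c$, the function $\pi$ is nonzero on $Y$, and the generic point of $Y$ maps to $Z^\circ$.

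Let $y$ be a generic point of $Y\cap\{\pi=t=0\}$. Its closure in $\Spec k[[u]]$ has dimension at least $2m-c$. So the $2m$ sewing points at $y$ generate a field of transcendence degree at least $2m-c$ over $k$. Thus at least $m-c\ge e$ of the pairs are jointly generic over $k$, and they span $N_\beta$.

Dominate $\cO_{Y,y}$ by a discrete valuation ring with the same fraction field. Pass to the completed algebraic closure $K'$, with valuation ring $O'\supset O$. We obtain sewing points on $\cC'_{O'}$ whose reductions span $N_\beta$, and parameters $t^0_i$ in the maximal ideal, such that $C_{t^0}\in Z^\circ(K')$.

\emph{Step 3: pinching.} Keep these sewing points fixed and vary $t$. By Proposition \ref{propsewing} and \eqref{eqnfactor},
\[M(C_t)\{n\}\cong\ker\bigl(A+\epsilon\,\Theta_\beta(t)\,\epsilon^*\bigr).\]
By Lemma \ref{lemlinear}, there is a set $J$ of $m-e$ indices such that the $e$ coordinates of $\Theta_\beta$ and the variables $t_J=(t_i)_{i\in J}$ form a coordinate system of $O'[[t]]$. The fiber $\Theta_\beta(t)=\Theta_\beta(t^0)$ is therefore an open unit polydisc with coordinates $t_J$.

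Choose a closed polydisc in it that contains both $t_J=t^0_J$ and $t_J=0$. The spectrum of its Tate algebra is irreducible and Jacobson, and it maps to $\Mbar_g$. By Lemma \ref{lemdetermine}, its closed points map to $\Mbar_g(X)$. By constructibility, all its points do. The image meets $Z^\circ$, which is open in $\Mbar_g(X)$. Hence the image lies in $\Zbar\cap\Mbar_g(\bX)$. At $t_J=0$ the curve is irreducible with $\delta$ nodes, where $2c\le\delta\le m$.

\emph{Step 4: making the nodes general.} The preimage of $\Zbar\cap\Mbar_g(\bX)$ in $\cM_{g-\delta,2\delta}$ is now nonempty, and has codimension at most $c$. So its fiber over some $C\in\cM_{g-\delta}(k)$ has a component of codimension at most $c$ in $(C^2)^\delta$. That component dominates a product of $\delta-c\ge c$ factors $C^2$. As $\dim\Sym^2N(C)=c$, its general point is a spanning curve.
\end{proof}

For a smooth curve $C$ of genus less than $g$, let $\mathcal N_g(C)\subset\Mbar_g$ be the set of curves obtained by gluing $g-g(C)$ pairs of points of $C$. It is irreducible.

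\begin{corollary}\label{corbounded}
Let $g\ge g_1$, and let $Z$ be a component of $\cM_g(\bX)$. There is a smooth curve $C$ of genus less than $g_1$, with $\bX(C)\cong\bX$, such that $\mathcal N_g(C)\subset\Zbar$.
\end{corollary}

\begin{proof}
Take the spanning curve of Proposition \ref{proppinch}. Its normalization lies on a component $Z'$ of $\cM_{g'}(\bX)$, with $g'<g$. The curves of genus $g$ with normalization in $Z'$ form an irreducible subset of $\Mbar_g(\bX)$. By Lemma \ref{lemspan}(2), this subset lies in $\Zbar$. If $g'<g_1$, we are done. Otherwise $\mathcal N_{g'}(C)\subset\overline{Z'}$ by induction, and then $\mathcal N_g(C)\subset\Zbar$.
\end{proof}

\section{Exchanging two factors}\label{secexchange}

\subsection{A curve with zero matrix}

\begin{lemma}\label{lemzero}
There is a smooth curve $D/k$ of bounded genus and $a$-number one whose $1\times1$ matrix $A$ is zero.
\end{lemma}

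\begin{proof}
Glue $2n$ supersingular elliptic curves along enough general pairs for Lemma \ref{lemspan}(3) to apply. Points of $a$-number one are dense in the supersingular locus of $\cA_{2n}$ \cite[Theorem 4.9]{LO}. So there is a smooth curve $D$ of bounded genus such that $X(D)$ is supersingular of dimension $2n$ and $a$-number one. The condition is constructible, so we may take $D$ over $k$.

We have $M(D)=\mathbb E/\mathbb E\Psi$, where $\Psi$ is a $W(k)$-linear combination of $F^{2n},\dots,F,1,V,\dots,V^{2n}$ with unit extreme coefficients and with the same Newton polygon as $M(D)$ \cite[\S 5]{LNV}. Thus the coefficients of $F^j$ and $V^j$ have valuation at least $n-j/2$. Since $p=FV$, the image of $\Psi$ in $E(k)$ is zero. Hence $M(D)/(F^n,V^n)M(D)$ has length $n^2$. The polarization makes $M(D)\{n\}$ its dual. By Proposition \ref{propsewing} with no sewing pairs, $\ker A=E(k)$.
\end{proof}

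\subsection{The exchange}
Suppose $\bX=\bX(C)$ for a smooth curve $C/k$ of $a$-number $r$. Put
\[\bY=\bX\times\bX\times\bX(D)^{4r}.\]
For $i=1,2$, let $\Delta_i\subset\Def(\bY)$ be the locus where the $i$-th factor $\bX$ splits off and stays constant, while its complement becomes ordinary. It is an irreducible subset of $\Def(\bY)(\bX)$.

\begin{proposition}\label{propexchange}
The sets $\Delta_1$ and $\Delta_2$ lie in the same irreducible component of $\Def(\bY)(\bX)$.
\end{proposition}

\begin{proof}
Since $\Def(\bY)(X)$ is regular, it suffices to place them in the same connected component of it.

Let $A$ be a Hermitian matrix of $C$. The curve $C\sqcup C\sqcup D^{\sqcup4r}$ has the matrix $\mathbf A=A\oplus A\oplus0$ of size $6r$. Its system $\gamma$ is nondegenerate by construction. Choose many general sewing pairs for each pair of components, and put $S=\Spec k[[t]]$. Let $H$ be the spectrum of the completed local ring at $\mathbf A$ of the space of Hermitian matrices. By Lemmas \ref{lemspan} and \ref{lemlinear} we have two submersions
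\[\psi\colon S\to\Def(\bY),\qquad\Phi=\mathbf A+\Theta_\gamma\colon S\to H.\]
Let $H_X\subset H$ be the set where the kernel is geometrically isomorphic to $M\{n\}$. The residue field of each point of $S$ has a valuation of rank at most one centered at the closed point. So Proposition \ref{propsewing} and Lemma \ref{lemdetermine} give $S(X)=\Phi^{-1}(H_X)$.

Let $s_i\in S$ be the generic point of the subspace where all nodes on the $i$-th copy of $C$ persist. By Lemma \ref{lemspan}, applied to the rest of the curve, $\psi(s_i)\in\Delta_i$. The matrix $G$ is block diagonal for the connected components. Hence $\Phi(s_i)$ lies in the irreducible set $H_i\subset H_X$ of matrices that are the direct sum of the $i$-th block $A$ and an invertible matrix.

Call two points of $H_X$ \emph{linked} if a chain of specializations and generizations in $H_X$ joins them. As $\Phi$ is a submersion, preimages of linked points lie in the same connected component of $S(X)$. It remains to link $H_1$ with $H_2$.

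For Hermitian $2r\times2r$ matrices $B,B'$, put
\[\mathbf A(B,B',z)=\begin{pmatrix}A\oplus A&B[z]&B'[z]\\ [z]B&0&[z^2]\\ [z]B'&[z^2]&0\end{pmatrix}.\]
This equals $\mathbf A$ at $z=0$. For $z\ne0$, eliminating the last two blocks shows that its kernel is isomorphic to
\[\ker\bigl((A\oplus A)-BB'-B'B\bigr).\]
Suppose $(B,B')$ varies over an irreducible affine variety $\Spec\Lambda$, and this kernel is always $M\{n\}$. Then $\mathbf A(B,B',z)$ maps the irreducible scheme $\Spec\Lambda((z))$ into $H_X$. So the points of $H_X$ given by the members of the family are all linked.

The group $\operatorname{GL}_{2r}(E)$ is open in an affine space, hence irreducible. Letting $\chi$ run over it, we first use the family
\[B=1,\qquad B'=\tfrac12\bigl((A\oplus A)-\chi(A\oplus1)\chi^*\bigr).\]
Its kernel is $\ker\bigl(\chi(A\oplus1)\chi^*\bigr)\cong M\{n\}$. At $\chi=1$ we have $B'=0\oplus\frac12(A-1)$. Keep this $B'$, and use the second family $B=[w]\oplus1$ with $w\in\mathbb A^1$. This does not change $BB'+B'B$. At $w=0$ the first block $A$ splits off, so the point lies in $H_1$. In the same way, the member where $\chi$ swaps the two blocks is linked to $H_2$.
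\end{proof}

\section{Irreducibility of the strata}\label{secproofs}

\subsection{Proof of Theorem \ref{thmleaf}}
For $h=0$ the locus is the ordinary locus, which is open and dense in $\cM_g$. Let $h\ge1$ and $\mathcal L=\cA_g(\bX)$.

\emph{There is at most one component.} Let $Z_1,Z_2$ be components of $\cM_g(\bX)$. Corollary \ref{corbounded} gives smooth curves $C_1,C_2$ of bounded genus with $\bX(C_i)\cong\bX$ and $\mathcal N_g(C_i)\subset\Zbar_i$. Glue $C_1\sqcup C_2\sqcup D^{\sqcup4r}$ along general pairs to get a stable curve $C_0$ of genus $g$. If $g$ exceeds a bounded number, we can arrange that any two components meet, that $C_0$ is spanning, and that the loops on each $C_i$ span $N(C_i)$. Note that $\bX(C_0)\cong\bY$.

The complement of $C_i$ in $C_0$ is a connected stable pointed curve. Replace it by an arbitrary stable pointed curve of the same genus and number of points, with $h=0$. This gives an irreducible family $\mathcal F_i\subset\Mbar_g(\bX)$. Every member is spanning, because of the loops on $C_i$. One member has an irreducible rational complement. It lies in the closure of $\mathcal N_g(C_i)$, as one sees by smoothing one node that joins it to $C_i$. By Lemma \ref{lemspan}(2), $\mathcal F_i$ lies in $\Zbar_i$ and meets no other component of $\Mbar_g(\bX)$.

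Let $s_i\in\Def(C_0)$ be the generic point of the locus where only the complement of $C_i$ is deformed. Then $s_i$ maps to $\mathcal F_i$, and $\psi_{C_0}(s_i)\in\Delta_i$. By Proposition \ref{propexchange}, both images lie in one irreducible component of $\Def(\bY)(\bX)$. Its preimage under the submersion $\psi_{C_0}$ is irreducible and contains $s_1$ and $s_2$. Thus one component of $\Mbar_g(\bX)$ meets both $\mathcal F_1$ and $\mathcal F_2$. Hence $Z_1=Z_2$.

\emph{There is at least one component.} Take $A$ from Lemma \ref{lempresent}. Sew $D^{\sqcup h}$ along a bounded number of general pairs, so that $\Theta_\gamma$ is a submersion onto the completed space of Hermitian matrices at $0$. The generic point of the arc $[z]A[z]$ has kernel $M\{n\}$. By Proposition \ref{propsewing}, Lemma \ref{lemdetermine} and constructibility, there is a stable curve $C/k$ of bounded genus with $\bX(C)\cong(X,\lambda')$ for some polarization $\lambda'$.

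Write $\lambda'=\lambda u$, where $u\in\operatorname{Aut}(X)$ is fixed by the Rosati involution of $\lambda$. The commutative ring $\mathbb Z_p[u]$ is finite over $\mathbb Z_p$. As $p$ is odd, Hensel's lemma gives $u=a^2+b^2$ in this ring. The matrix $\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$ is then an isomorphism $(X,\lambda')^2\cong\bX^2$.

For large $g$, glue two copies of $\widetilde C$ along general pairs to get a curve of genus $g$ that satisfies Lemma \ref{lemspan}(3). The set $\Def(\bX^2)(\bX)$ is nonempty, since one factor can be deformed to an ordinary group. Hence $\cM_g(\bX)$ is nonempty.

None of the bounds used above depends on $p$. \qed

\begin{corollary}\label{corversal}
For $g\ge g_0(h)$, the map $\psi_C$ is a submersion for all $C$ in a dense open subset of $\cM_g(\bX)$.
\end{corollary}

\begin{proof}
We may assume $h\ge1$. For smooth $C$, the condition is that multiplication $\Sym^2N(C)\to H^0(C,(\Omega^1)^{\otimes2})$ is injective. This is an open condition on $\cM_g(\bX)$. Over the deformation space of the spanning curve of Proposition \ref{proppinch}, the cotangent map of $\psi$ is split injective. So the condition holds at the generic point of $\cM_g(\bX)$.
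\end{proof}

\subsection{Proof of Theorem \ref{thmstrata}}
The locus of $p$-rank at most $g-j$ has codimension $j$ in both $\cA_g$ and $\cM_g$ \cite{NO,FG}. So $\Sigma$ contains a leaf with $h\le c$, and $\tau^{-1}(\Sigma)$ is nonempty by Theorem \ref{thmleaf}.

Let $Z$ be a component of $\tau^{-1}(\Sigma)$. It has codimension at most $c$. Let $Z^\circ\subset Z$ be the dense open set of curves that have $h\le c$ and lie on no other component. If $\cM_g(\bX)$ meets $Z^\circ$, then it lies in $Z$, because it is irreducible. By Corollary \ref{corversal}, there is thus a curve $C\in Z^\circ(k)$ for which $\psi_C$ is a submersion.

By (L2) and Chevalley's theorem, having geometrically isomorphic polarized $p$-divisible groups is a constructible relation on $\cA_g$. So $\Sigma$ is a union of leaves over every algebraically closed extension of $k$. Its germ at $\tau(C)$ is therefore the preimage of a closed set $\Sigma_0\subset\Def(\bX(C))$ of pure codimension $c$. The germ of $Z$ at $C$ is $\psi_C^{-1}(\Sigma_0)$. Hence $Z$ has codimension $c$, and the generic points of $Z$ and $\Sigma$ have geometrically isomorphic polarized $p$-divisible groups.

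The set of points of $\Sigma$ whose leaf meets $\tau(Z^\circ)$ is constructible and contains the generic point. So it contains a dense open set. If $Z'$ is also a component, some $\cM_g(\bX)$ therefore meets both $Z^\circ$ and $Z'^\circ$. It lies in both components, and $Z=Z'$.

Finally, Newton and Ekedahl--Oort strata of codimension $c<g$ have positive $p$-rank, so they are irreducible by Theorem \ref{thmknown}. The locus of $a$-number at least $a$ in $\cA_g$ is the closure of an Ekedahl--Oort stratum of codimension $a(a+1)/2$ \cite{EG}. \qed

\begin{example}
There are four Ekedahl--Oort types of $p$-rank $g-3$, with codimensions $3$, $4$, $5$ and $6$. They are studied for curves in \cite{P09}. For large $g$, each of them defines an irreducible subvariety of $\cM_g$. So does the condition that the Newton slopes other than $0$ and $1$ consist of exactly $2h$ slopes $1/2$, for any fixed $h$.
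\end{example}

\end{document}
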